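\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\aug}{\mathfrak{a}}

\begin{document}

\title{On the Number of Iterated Integrals Needed to Invert the Signature of a Lattice Path}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a reduced lattice path with $L$ steps is determined by the first $O(L(\log\log L)^{2}/\log L)$ levels of its signature. The previous bounds were linear in $L$. Equivalently, a nontrivial element in the $n$-th term of the lower central series of a free group has length at least $cn\log n/(\log\log n)^{2}$. We also prove that the reduced path of a simple random walk is recovered with high probability from $O(\log L)$ levels, and that this order is optimal.
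\end{abstract}

\section{Introduction}

Let $\gamma:[0,1]\to\mathbb{R}^{d}$ ($d\geqslant2$) be continuous and of bounded variation. Its iterated integrals
\[
S^{n}(\gamma)=\int_{0<t_{1}<\cdots<t_{n}<1}d\gamma_{t_{1}}\otimes\cdots\otimes d\gamma_{t_{n}},\qquad n\geqslant1,
\]
are the levels of a tensor series $S(\gamma)=(1,S^{1}(\gamma),S^{2}(\gamma),\cdots)$, called the signature of $\gamma$. By Chen's identity, concatenation of paths corresponds to multiplication of signatures. A piece of path followed by its reversal therefore leaves no trace in $S(\gamma)$.

Nothing else is lost. This was proved by K.T. Chen \cite{chen} for piecewise regular paths, and by B. Hambly and T. Lyons \cite{HL} for paths of bounded variation. Y. Le Jan and Z. Qian \cite{LQ} showed that the Stratonovich signature determines the Brownian path, and X. Geng and Z. Qian \cite{GQ} extended this to hypoelliptic diffusions. The case of weakly geometric rough paths was settled in \cite{BGLY}, and reconstruction procedures were developed in \cite{LX,geng,CL}.

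Any actual inversion can use only finitely many levels, so one wants to know how many are needed. In \cite{LQ,GQ} a path is coded by the word of small boxes that it visits. This word is read off from an iterated integral of localized $1$-forms, with one integration for each letter. The basic model for such words is a lattice path, and Hambly and Lyons \cite{HL} proved that a reduced lattice path with $L$ steps is determined by a number of levels proportional to $L$. The natural question is whether one really has to spend a fixed number of integrations on every step.

The same question has a longer history in group theory. Lattice paths modulo backtracking form a free group. By a theorem of Magnus and Witt (see \cite[Chapter 5]{MKS}), the levels $1,\cdots,n-1$ of the signature vanish exactly on the $n$-th term of its lower central series. Let $\alpha(n)$ be the least length of a nontrivial element of this subgroup, for the free group of rank two. R. Fox \cite{fox} proved that $\alpha(n)\geqslant n/2$, and J. Malestein and A. Putman \cite{MP} proved that $\alpha(n)\geqslant n$. In the other direction, the constructions of A. Elkasapy and A. Thom \cite{ET,elk} give $\alpha(n)=O(n^{1.441})$. These short words underlie G. Kuperberg's improvement \cite{kup} of the Solovay--Kitaev algorithm. To our knowledge, it has remained open whether $\alpha(n)/n$ is unbounded. For monotone paths much more is known: there the question is the reconstruction of a word from its subsequences, and $O(\sqrt{L})$ levels suffice \cite{KR}. That argument uses a coordinate which increases at every step, and a general path has none.

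In this paper we show that $o(L)$ levels determine every reduced lattice path, so that $\alpha(n)/n\to\infty$. There are three difficulties. The first is that over the rational numbers a coordinate of the signature may take many values along the path, which makes it expensive to single out one edge. We work modulo $2$ instead, where one coordinate halves any set of edges on which it is not constant. The second is that modulo $2$ the linear bound is sharp, as the word $a^{2^{s}}$ shows. We prove that powers are the only reason for this. The third is that a general path mixes periodic and aperiodic stretches on many scales, and these need arguments in different characteristics. We join them by a gluing lemma, which is a polynomial version of the iterated integral of localized $1$-forms in \cite{LQ,GQ}.

We also prove a finite counterpart of the almost sure theorems of \cite{LQ,GQ}: for a random walk, logarithmically many levels are enough.

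\section{Main results and idea of the proof}

Let $\FF$ be the free group on $a_{1},\cdots,a_{d}$, and let $e_{1},\cdots,e_{d}$ be the standard basis of $\mathbb{R}^{d}$.

\begin{defn}
A \textit{lattice path} is a path starting at the origin and made of finitely many steps $\pm e_{i}$. We identify it with a word $w$ in the letters $a_{i}^{\pm1}$, and write $|w|$ for its length. It is \textit{reduced} if no step is immediately retraced, and \textit{monotone} if all its steps are positive.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $d\geqslant2$ and $L\geqslant16$. If two reduced lattice paths in $\mathbb{Z}^{d}$ with at most $L$ steps have the same signature up to level
\[
C\,\frac{L(\log\log L)^{2}}{\log L},
\]
then they are equal.
\end{thm}

Comparing a path with the constant path gives the group theoretic form of this statement.

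\begin{thm}\label{lcs}
There is an absolute constant $c>0$ such that, for $n\geqslant16$, every nontrivial element in the $n$-th term of the lower central series of a free group has length at least $cn\log n/(\log\log n)^{2}$.
\end{thm}

Typical paths need far fewer levels.

\begin{thm}\label{random}
Fix $d\geqslant2$ and let $n\geqslant2$. Let $w$ be either the reduced path of an $n$-step simple random walk on $\mathbb{Z}^{d}$, or a uniformly chosen monotone path with $n$ steps.

(1) With probability at least $1-1/n$, no other reduced path of length at most $|w|$ has the same signature as $w$ up to level $6\lceil3\log_{2}n\rceil+1$.

(2) For fixed $\theta<1$, any function of the signature up to level $\theta\log_{d}n$ returns $w$ with probability tending to $0$ as $n\to\infty$.
\end{thm}

\begin{rem}
For monotone paths of given length $n\geqslant k$, the signature up to level $k$ carries the same information as the $k$-deck, that is, the multiset of subsequences of length $k$. Theorem \ref{random} thus says that almost every word of length $n$ is determined by its $O(\log n)$-deck. For arbitrary words, decks of order $\exp(c\sqrt{\log n})$ can be necessary \cite{DS}.
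\end{rem}

We now describe the proof of Theorem \ref{main}. We regard the coordinates of the signature as polynomial functions on $\FF$, and call the first level at which a word is detected its \textit{depth}. The aim is to construct a polynomial of degree $o(|w|)$ which separates $w$ from the identity. A \textit{run} is a stretch of $w$ consisting of many repetitions of one word. The proof has three steps.

(1) Step one: an interpolation result away from runs.

We show that if a cyclic word is not a proper power, then some piece of it has a definitely larger ratio of depth to length modulo $2$. The ratio never exceeds $1$. A word with a large ratio must therefore be largely covered by runs. It follows that on a stretch with few long runs, every function agrees with a polynomial whose degree is much smaller than the length of the stretch.

(2) Step two: constructing $1$-forms along runs.

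Here we work over $\Q$. We show that every periodic function along a run is a polynomial of degree less than the period, however long the run is. This lets us detect the direction of the run, and the edges by which the path enters and leaves it.

(3) Step three: gluing the local constructions.

We show that if $w$ is covered by intervals on which such forms exist, then its depth is at most a constant times the sum of their degrees. A pigeonhole argument on the lengths of the runs then gives a cover with a small sum.

Theorem \ref{random} is proved separately at the end of the next section.

\section{Proof of the main results}

\subsection{Polynomial functions on the Cayley tree}

Let $\K$ be $\Q$ or $\mathbb{F}_{2}$, and let $\aug$ be the augmentation ideal of the group ring $\K[\FF]$. The Magnus expansion $a_{i}\mapsto1+X_{i}$ identifies $\K[\FF]/\aug^{k+1}$ with the algebra of noncommutative polynomials in $X_{1},\cdots,X_{d}$ truncated at degree $k$. Let $P_{k}$ be the space of functions $\FF\to\K$ whose linear extensions vanish on $\aug^{k+1}$. It is spanned by the Magnus coefficients of the monomials of degree at most $k$, and these are defined over $\mathbb{Z}$. For real $k\geqslant0$ we put $P_{k}=P_{\lfloor k\rfloor}$.

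The signature is the homomorphism $a_{i}\mapsto\exp(e_{i})$, and $X_{i}\mapsto\exp(e_{i})-1$ is an isomorphism of truncated algebras over $\Q$. Hence $P_{k}(\Q)$ is also the span of the coordinates of the signature up to level $k$.

For $g\neq1$, let $\dep_{\K}(g)$ be the largest $k$ with $g-1\in\aug^{k}$. We write $\dep_{2}$ when $\K=\mathbb{F}_{2}$. The elements of depth at least $m$, together with $1$, form a normal subgroup $D_{m}$. The space $P_{m-1}$ separates $g$ from $h$ if and only if $g\not\equiv h$ modulo $D_{m}$. For $\K=\Q$, the $D_{m}$ are the terms of the lower central series.

An edge of the Cayley tree is a pair $(g,i)$, with \textit{tail} $g$, \textit{head} $ga_{i}$ and \textit{label} $i$. Let $E_{k}$ be the space of functions $f$ on edges such that $f(\cdot,i)\in P_{k}$ for every $i$. We call its elements \textit{forms of degree at most} $k$. Two edges are not separated by $E_{m-1}$ if and only if they have the same label and their tails are congruent modulo $D_{m}$. We use the following facts repeatedly.

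\begin{itemize}
\item $P_{k}$ is invariant under left and right translations, since $\aug^{k+1}$ is a two-sided ideal. In particular, if $H\in P_{k}$, then $H(\mathrm{tail})$ and $H(\mathrm{head})$ belong to $E_{k}$.
\item $P_{k}P_{l}\subset P_{k+l}$, and hence $E_{k}E_{l}\subset E_{k+l}$. Indeed, $g\mapsto g\otimes g$ maps $\aug$ into $\aug\otimes\K[\FF]+\K[\FF]\otimes\aug$.
\item Every $f\in E_{k}$ has a primitive $\Sigma f\in P_{k+1}$, defined by $\Sigma f(1)=0$ and $\Sigma f(ga_{i})-\Sigma f(g)=f(g,i)$. On Magnus coefficients, this operation appends $X_{i}$ to a monomial.
\end{itemize}

For a reduced word $w$ of length $L$, we denote its vertices in the tree by $g_{0}=1,\cdots,g_{L}=w$, its edges by $\varepsilon_{1},\cdots,\varepsilon_{L}$, and the exponent of its $t$-th letter by $\sigma_{t}=\pm1$. Thus
\[
\Sigma f(g_{t})=\sum_{s\leqslant t}\sigma_{s}f(\varepsilon_{s}).
\]
A \textit{factor} of $w$ is a nonempty block of consecutive letters. A \textit{cyclic factor} is a factor of a cyclic rotation.

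The following estimate is classical.

\begin{lem}\label{trivial}
For a nonempty reduced word $w$ we have $\dep_{\Q}(w)\leqslant\dep_{2}(w)\leqslant|w|$. Moreover, $\dep_{2}(w^{N})\leqslant N\dep_{2}(w)$ for $N\geqslant1$.
\end{lem}

\begin{proof}
The first inequality holds because the Magnus coefficients are integers. Modulo $2$ we have $(1+Y)^{N}=1+Y^{q}+\cdots$, where $q$ is the largest power of $2$ dividing $N\neq0$. This gives the last assertion, since the free algebra has no zero divisors. Now write $w=a_{i_{1}}^{N_{1}}\cdots a_{i_{r}}^{N_{r}}$ with consecutive indices distinct, and let $q_{j}$ correspond to $N_{j}$. The monomial $X_{i_{1}}^{q_{1}}\cdots X_{i_{r}}^{q_{r}}$ can only arise by taking its $j$-th block from the $j$-th syllable. Its coefficient is therefore odd, and its degree is at most $|w|$.
\end{proof}

The next lemma is the familiar device of isolation by parity checks (compare \cite{VV}).

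\begin{lem}\label{checks}
Let $\K=\mathbb{F}_{2}$. Suppose that $E_{m}$ separates an edge $\varepsilon$ from each of $n\geqslant1$ other edges. Then there is a product of at most $1+\lfloor\log_{2}n\rfloor$ elements of $E_{m}$ which equals $1$ at $\varepsilon$ and vanishes on those edges.
\end{lem}

\begin{proof}
Exactly half of the $f\in E_{m}$ with $f(\varepsilon)=1$ vanish at any given one of the other edges. So some such $f$ vanishes on at least half of them. Repeat this with the edges that remain.
\end{proof}

\subsection{A descent in characteristic two and an interpolation result}

In this subsection $\K=\mathbb{F}_{2}$ unless otherwise stated. We allow the letters of a word to carry positive weights, and the weight of a factor is the sum of the weights of its letters. The following proposition is the core of the paper.

\begin{prop}\label{key}
There are absolute constants $\eta\in(0,1/2)$ and $K_{0}\geqslant1$ with the following property. Let $w$ be a cyclically reduced word which is not a proper power, with total weight $W$ and with $\dep_{2}(w)=K\geqslant K_{0}$. Then $w$ has a cyclic factor $v$ of weight $xW$ such that
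\[
x\leqslant\tfrac{1}{2}\qquad\text{and}\qquad\dep_{2}(v)\geqslant x^{1-\eta}K.
\]
\end{prop}

\begin{proof}
Suppose not. Then there is a sequence of counterexamples with $\beta:=1-\eta\to1$ and $K\to\infty$. We first examine one of them.

Arrange the vertices of $w$ on a circle by identifying $g_{L}$ with $g_{0}$; these two are congruent modulo $D_{K}$. Suppose that $n\geqslant2$ points of the circle are congruent modulo $D_{m}$, where $m\leqslant K$. They cut the circle into $n$ cyclic factors lying in $D_{m}$, one of which has weight at most $W/n$. As $w$ is a counterexample, we obtain
\begin{equation}
m<n^{-\beta}K.\label{girth}
\end{equation}
For a set $Z$ of at least two edges of $w$, let $m(Z)$ be the least degree of a form which is not constant on $Z$. Since $w$ is cyclically reduced, distinct edges with the same label have distinct tails on the circle. Applying (\ref{girth}) to these tails with $m=\min(m(Z),K)$, when this number is positive, gives
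\begin{equation}
m(Z)<|Z|^{-\beta}K.\label{split}
\end{equation}
We say that $Z$ has \textit{price at most} $s$ if some form of degree at most $sK$ agrees with the indicator of $Z$ on the edges of $w$. In that case a form of degree $m(Z)$ splits $Z$ into two nonempty parts, each of price at most $s+m(Z)/K$.

\medskip
\noindent(i) \textit{A set with a small price is large.} Let $Z$ have $n\geqslant1$ elements and price at most $s$. Split it repeatedly, always keeping a smallest part, until one edge is left. The set which is split at the $l$-th step from the end has at least $2^{l}$ elements. The resulting indicator $f$ of a single edge satisfies $\Sigma f(w)\neq0$, so $K\leqslant1+\deg f$. By (\ref{split}),
\begin{equation}
1\leqslant\frac{1}{K}+s+\sum_{l=1}^{\lfloor\log_{2}n\rfloor}2^{-l\beta}.\label{price}
\end{equation}

\medskip
\noindent(ii) \textit{A distinguished edge.} Let $j=\lceil3^{-\beta}K\rceil$. In the Cayley graph of $\FF/D_{j}$, the word $w$ traces a closed walk without backtracking. By (\ref{girth}) it visits each vertex at most twice.

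Suppose that each edge of this walk is traversed at least twice. Every visit to a vertex uses two distinct half-edges. So each vertex of the walk has exactly two half-edges in use and is visited exactly twice. The walk then goes twice around a cycle and $w$ is a square, contrary to the hypothesis. Hence some edge $\varepsilon_{*}$ of $w$ is separated from all the others by $E_{j-1}$, where $j-1<3^{-\beta}K$.

\medskip
\noindent(iii) \textit{Removing the low degrees.} Put $\delta=2^{-50}$, and let $Z_{0}$ be the set of edges of $w$ which $E_{\delta K}$ does not separate from $\varepsilon_{*}$. For $i\geqslant0$, consider the edges which are first separated from $\varepsilon_{*}$ at a degree in $(2^{-i-1}\delta K,2^{-i}\delta K]$. By (\ref{split}) and $\beta>1/2$, there are fewer than $(2^{i+1}/\delta)^{2}$ of them. By Lemma \ref{checks}, they are removed by at most $103+2i$ forms of degree at most $2^{-i}\delta K$. Edges with a different label are removed in degree $0$. All these forms equal $1$ on $Z_{0}$. Thus $Z_{0}$ has price at most
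\[
s_{0}:=\delta\sum_{i\geqslant0}(103+2i)2^{-i}=210\,\delta.
\]

\medskip
\noindent(iv) \textit{A chain of splittings.} Split $Z_{0}$ repeatedly, now keeping the part which contains $\varepsilon_{*}$. This gives $Z_{0}\supset Z_{1}\supset\cdots\supset Z_{r}=\{\varepsilon_{*}\}$. Put
\[
n_{k}=|Z_{k}|,\qquad s_{k+1}=s_{k}+m(Z_{k})/K.
\]
Both $Z_{k+1}$ and $Z_{k}\setminus Z_{k+1}$ have price at most $s_{k+1}$. By (ii), (iii) and (\ref{split}),
\[
\delta<s_{k+1}-s_{k}<\min(3^{-\beta},n_{k}^{-\beta}).
\]
In particular $r<n_{0}\leqslant\delta^{-2}$. Passing to a subsequence of counterexamples, we may assume that $r$ and the $n_{k}$ are constant and that the $s_{k}$ converge. From now on $s_{k}$ denotes the limit.

Let $q(s)$ be the least number $2^{l}$, with $l\geqslant0$ an integer, such that $2^{l}s\geqslant1$. In the limit, (\ref{price}) reads $2^{\lfloor\log_{2}n\rfloor}s\geqslant1$, which implies $n\geqslant q(s)$. We conclude that $s_{r}\geqslant1$, so that $r\geqslant1$, and that for $0\leqslant k<r$,
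\begin{equation}
\delta\leqslant s_{k+1}-s_{k}\leqslant\min\Big(\frac{1}{3},\frac{1}{n_{k}}\Big),\qquad n_{k}-n_{k+1}\geqslant q(s_{k+1}).\label{chain}
\end{equation}

\medskip
\noindent(v) \textit{No such chain exists.} Put $y_{k}=n_{k}s_{k}$. Since $n_{0}\leqslant1/\delta$, we have $y_{0}\leqslant210$. On the other hand, (\ref{chain}) gives $y_{k-1}\geqslant n_{k-1}s_{k}-1$, and hence
\begin{equation}
y_{k-1}-y_{k}\geqslant s_{k}q(s_{k})-1\geqslant0.\label{gain}
\end{equation}
For $1\leqslant i\leqslant43$, let $k_{i}<r$ be the last index with $s_{k_{i}}<2^{1-i}$. It exists because $s_{0}<2^{-42}$. We have $s_{k_{1}}\geqslant2/3$ and $n_{k_{1}}\geqslant2$, so $y_{k_{1}}\geqslant4/3$.

Fix $i\leqslant42$ and write $Y=y_{k_{i}}$. For $k\leqslant k_{i}$ we have $s_{k+1}-s_{k}\leqslant1/n_{k}\leqslant s_{k}/Y$. Therefore, for $1\leqslant l\leqslant k_{i}+1$,
\[
s_{k_{i}+1-l}\geqslant2^{1-i}\Big(\frac{Y}{Y+1}\Big)^{l}\geqslant2^{1-i}\Big(1-\frac{l}{Y+1}\Big).
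\]
Since $s_{k_{i+1}}<2^{-i}$, it follows that every index $k=k_{i}+1-l$ with $1\leqslant l<(Y+1)/2$ is larger than $k_{i+1}$. For these indices $q(s_{k})\geqslant2^{i}$. Summing (\ref{gain}), we get
\[
y_{k_{i+1}}-Y\geqslant\sum_{l\geqslant1}\Big(1-\frac{2l}{Y+1}\Big)_{+}\geqslant\frac{Y+1}{4}-\frac{1}{2}=\frac{Y-1}{4}.
\]
The second inequality holds because the trapezoidal rule overestimates the integral of a convex function. Thus $y_{k_{i+1}}-1\geqslant\frac{5}{4}(y_{k_{i}}-1)$, and
\[
y_{0}-1\geqslant\tfrac{1}{3}\big(\tfrac{5}{4}\big)^{42}>3000.
\]
This contradicts $y_{0}\leqslant210$.
\end{proof}

We now iterate the proposition. Fix an integer $Q\geqslant2$.

\begin{defn}
A \textit{run} of a reduced word $w$ is a factor $z$ which has a period at most $|z|/Q$. For $\ell\geqslant1$, let $R_{\ell}$ be the set of positions of $w$ covered by runs of length at least $\ell$. We denote by $\omega_{\ell}$ the weight which equals $1$ on $R_{\ell}$ and $1/Q$ elsewhere.
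\end{defn}

\begin{prop}\label{descent}
There is an absolute constant $C_{1}$ such that, with $M=\exp(C_{1}(\log Q)^{2})$, every factor $v$ of a reduced word $w$ satisfies
\[
\dep_{2}(v)\leqslant2\omega_{\ell}(v)+\ell M.
\]
\end{prop}

\begin{proof}
Put $\kappa=\lceil\eta^{-1}\log_{2}Q\rceil$ and $N_{0}=2\kappa Q$. Choose $C_{1}$, independently of $Q$, so that $M\geqslant2\kappa K_{0}Q^{1/\eta}N_{0}^{\kappa}$.

Suppose that $v$ violates the inequality. Starting from $v$, we perform rounds consisting of the following three operations, in which letters keep their weights.

(a) Delete cancelling pairs of end letters until the word is cyclically reduced.

(b) Write the word as $u^{N}$, where $u$ is not a proper power, and keep a lightest one of the $N$ copies of $u$.

(c) Pass to a cyclic factor given by Proposition \ref{key}.

Consider the ratio $\rho=\dep_{2}/\omega_{\ell}$ of the current word. Initially $\rho>2$. By Lemma \ref{trivial}, it never exceeds $Q$, and it does not decrease under (a) or (b). Operation (c) multiplies it by at least $x^{-\eta}\geqslant2^{\eta}$. Hence it is impossible to complete $\kappa$ rounds, and the product of the numbers $x$ over the completed rounds is at least $Q^{-1/\eta}$.

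The depth is initially larger than $\ell M$. It is preserved by (a), divided by at most $N$ in (b), and multiplied by at least $x$ in (c). As long as the exponents in (b) are less than $N_{0}$, the depth therefore stays at least $2\kappa K_{0}\ell$, and (c) can be applied. So within the first $\kappa$ rounds we meet a word $z=u^{N}$ with
\[
N\geqslant N_{0},\qquad|z|\geqslant\dep_{2}(z)\geqslant2\kappa\ell.
\]

The word $z$ is a concatenation of at most $\kappa$ factors of $w$, because only (c) can increase the number of pieces, and by at most one. The pieces of length at least $|z|/2\kappa$ cover at least half of $z$. Each of them has length at least $\ell$ and has the period $|u|\leqslant|z|/(2\kappa Q)$. They are thus runs of $w$ lying in $R_{\ell}$. It follows that $\omega_{\ell}(z)\geqslant|z|/2\geqslant\dep_{2}(z)/2$, which contradicts $\rho>2$.
\end{proof}

This bound on depths yields an interpolation result, which we can transfer to characteristic zero.

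\begin{prop}\label{interp}
Let $v$ be a factor of a reduced word $w$ of length $L$. Every $\Q$-valued function on the edges of $v$ is the restriction of a rational form of degree at most
\[
16\,\omega_{\ell}(v)+2\ell M(1+\log_{2}L).
\]
\end{prop}

\begin{proof}
Write $W=\omega_{\ell}(v)$ and $B=\ell M$. Fix an edge $\varepsilon$ of $v$, and work modulo $2$.

Let $\mu\geqslant2B$, and suppose that $n\geqslant1$ other edges of $v$ are not separated from $\varepsilon$ by $E_{\mu}$. Their tails, together with the tail of $\varepsilon$, cut out $n$ disjoint factors of $v$ of depth greater than $\mu$. By Proposition \ref{descent}, each factor has weight greater than $(\mu-B)/2\geqslant\mu/4$. Hence $n<4W/\mu$.

Consequently, every other edge is separated from $\varepsilon$ in degree at most $\max(2B,4W)$. For $i\geqslant0$, fewer than $2^{i+1}$ edges are first separated at a degree which exceeds $2B$ and lies in $(2^{1-i}W,2^{2-i}W]$. By Lemma \ref{checks}, the indicator of $\varepsilon$ among the edges of $v$ has degree at most
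\[
2B(1+\log_{2}L)+\sum_{i\geqslant0}(i+1)2^{2-i}W=2B(1+\log_{2}L)+16W.
\]
So the integer matrix which evaluates the Magnus coefficients up to this degree on the edges of $v$, label by label, has rank $|v|$ modulo $2$. It then has rank $|v|$ over $\Q$ as well.
\end{proof}

\subsection{Constructing polynomial 1-forms along runs}

From now on $\K=\Q$. The following definition lists what we need from each stretch of a reduced word $w$.

\begin{defn}
An interval $J=[l,r]$ of positions of $w$ has \textit{cost at most} $c$ if there are forms $O,G^{-},G^{+}\in E_{c}$ such that
\[
O(\varepsilon_{t})=\sigma_{t}\quad\text{and}\quad G^{-}(\varepsilon_{t})=G^{+}(\varepsilon_{t})=0\qquad\text{for }t\in J,
\]
while $G^{-}(\varepsilon_{l-1})\neq0$ and $G^{+}(\varepsilon_{r+1})\neq0$. A condition on an edge which does not exist is void.
\end{defn}

Applying Proposition \ref{interp} to $J$ together with its neighbouring positions, we see that every interval has cost at most
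\begin{equation}
16(\omega_{\ell}(J)+2)+2\ell M(1+\log_{2}L).\label{gapcost}
\end{equation}
For runs we need a bound which does not depend on the length. The next lemma is proved by a dimension count of the kind used for sheaves on graphs in \cite{fried}.

\begin{lem}\label{periodic}
Let $u$ be a cyclically reduced word of length $p$ which is not a proper power. Let $\Lambda$ be the line through $1$ in the Cayley tree spelled by $\cdots uuu\cdots$. Every function on the vertices of $\Lambda$ which is invariant under left multiplication by $u$ is the restriction of an element of $P_{p-1}$.
\end{lem}

\begin{proof}
Invariant functions are functions on the quotient of $\Lambda$, which is a labelled cycle with $p$ vertices. For a letter $x=a_{i}^{\pm1}$, let $A_{x}$ be the set of vertices of the cycle at which $x$ can be read. Each vertex belongs to exactly two of these sets, and reading $x$ is a bijection $A_{x}\to A_{x^{-1}}$.

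Let $V_{k}$ be the space of invariant functions which are restrictions of elements of $P_{k}$. Since $\dim V_{0}=1$, it suffices to prove that $V_{k+1}=V_{k}$ implies $\dim V_{k}=p$.

Write $V=V_{k}$. Let $U$ be the space of functions on the edges of the cycle spanned by
\[
\mathbf{1}_{\{\mathrm{label}=i\}}H(\mathrm{tail})\quad\text{and}\quad\mathbf{1}_{\{\mathrm{label}=i\}}H(\mathrm{head}),\qquad H\in V,\ 1\leqslant i\leqslant d.
\]
These are restrictions of elements of $E_{k}$. Those elements of $U$ whose signed sum around the cycle is zero have invariant primitives. Adding the constants, we get $\dim V_{k+1}\geqslant\dim U$.

Let $B$ be any set of vertices whose evaluation functionals form a basis of the dual of $V$. Then
\[
2\dim V_{k+1}\geqslant2\dim U\geqslant\sum_{x}\dim V|_{A_{x}}\geqslant\sum_{x}|B\cap A_{x}|=2\dim V.
\]
If $V_{k+1}=V$, equality holds throughout, for every such $B$.

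Equality in the second inequality means that the tail and head restrictions give the same space for each label. In other words, reading $x$ identifies $V|_{A_{x}}$ with $V|_{A_{x^{-1}}}$. Equality in the third gives $\dim V|_{A_{x}}=|B\cap A_{x}|$. Choosing $B$ to contain a maximal independent subset of the complement $A_{x}^{c}$, we obtain
\[
\dim V=\dim V|_{A_{x}}+\dim V|_{A_{x}^{c}}.
\]
So $V$ is stable under multiplication by $\mathbf{1}_{A_{x}}$. Together these facts show that $V$ is stable under the operators
\[
(T_{x}H)(s)=\begin{cases}
H(sx), & s\in A_{x},\\
0, & s\notin A_{x}.
\end{cases}
\]

Applying these operators to the constant function $1$, we find that for every reduced word, $V$ contains the indicator of the set of vertices at which the word can be read. A given rotation of $u$ can be read at exactly one vertex. This is because $u$ is not a proper power, and a nontrivial element of a free group is not conjugate to its inverse. Hence $V$ contains the indicator of every vertex.
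\end{proof}

A run with least period $p$ is \textit{maximal} if it cannot be extended by one letter, on either side, to a factor with period $p$. Every run lies in a maximal one.

\begin{prop}\label{runcost}
A maximal run $J$ has cost at most $|J|/Q$.
\end{prop}

\begin{proof}
Let $p\leqslant|J|/Q$ be the least period. After a left translation, the run lies on a line $\Lambda$ as in Lemma \ref{periodic}. For each label, the direction in which an edge of $\Lambda$ is traversed depends only on the image of its tail in the cycle. The lemma therefore gives $O\in E_{p-1}$.

Suppose that the run ends at a vertex with image $s$ in the cycle, and that the next letter of $w$ is $x$. Since $w$ is reduced and the run is maximal, $s\notin A_{x}$. Choose $H\in P_{p-1}$ which restricts on $\Lambda$ to the indicator of $s$, and put
\[
G^{+}=\begin{cases}
\mathbf{1}_{\{\mathrm{label}=i\}}H(\mathrm{tail}), & x=a_{i},\\
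\mathbf{1}_{\{\mathrm{label}=i\}}H(\mathrm{head}), & x=a_{i}^{-1}.
\end{cases}
\]
This form vanishes on every edge of $\Lambda$, and equals $1$ on the next edge of $w$. The form $G^{-}$ is obtained by reversing the word.
\end{proof}

\subsection{Completing the proof: a gluing lemma}

The next result converts the local forms into a single iterated integral which does not vanish. It generalizes the syllable argument in Lemma \ref{trivial}, and it is here that the ordering of $\Q$ is used.

\begin{prop}\label{glue}
Let $w$ be a reduced word of length $L\geqslant1$. Let $J_{1},\cdots,J_{m}$ be intervals covering $[1,L]$, none of which can be omitted. If $J_{i}$ has cost at most $c_{i}$, then
\[
\dep_{\Q}(w)\leqslant\sum_{i=1}^{m}(6c_{i}+2).
\]
\end{prop}

\begin{proof}
Write $J_{i}=[l_{i},r_{i}]$, ordered from left to right, and put $r_{0}=0$. Since the cover is minimal,
\[
r_{i-1}<l_{i+1}-1\leqslant r_{i}<r_{i+1}\qquad(1\leqslant i<m).
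\]
Let $O_{i},G_{i}^{\pm}$ be the forms associated with $J_{i}$. For a polynomial $H$, let $\overline{H}$ denote the form $H(\mathrm{tail})+H(\mathrm{head})$. We construct polynomials $H_{i}$ such that
\begin{equation}
H_{i}(g_{t})=0\ \text{ for }t\leqslant r_{i-1},\qquad H_{i}(g_{t})>0\ \text{ for }r_{i-1}<t\leqslant r_{i}.\label{state}
\end{equation}
We start with $H_{1}=\Sigma O_{1}$. Given $H_{i}$, define
\[
H_{i}'=\Sigma\big(\overline{H_{i}}\,O_{i}\,(G_{i+1}^{-})^{2}\big),\qquad H_{i+1}=\Sigma\big(\overline{H_{i}'}\,O_{i+1}\,(G_{i}^{+})^{2}\big).
\]

Consider the increment of $H_{i}'$ along the $t$-th step of $w$. It is zero for $t\leqslant r_{i-1}$. It is nonnegative for $r_{i-1}<t<l_{i+1}$, since these positions belong to $J_{i}$, and it is positive for $t=l_{i+1}-1$. It is zero again for $t\in J_{i+1}$. Thus $H_{i}'(g_{t})$ vanishes for $t\leqslant r_{i-1}$ and is positive for $l_{i+1}-1\leqslant t\leqslant r_{i+1}$.

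The increment of $H_{i+1}$ is then zero for $t\leqslant r_{i-1}$ and for $t\in J_{i}$, hence for all $t\leqslant r_{i}$. It is nonnegative for $r_{i}<t\leqslant r_{i+1}$, and positive for $t=r_{i}+1$. This proves (\ref{state}) for $H_{i+1}$.

In the end $H_{m}(w)>0=H_{m}(1)$. The degree of $H_{1}$ is at most $c_{1}+1$, and the $i$-th step adds at most $3c_{i}+3c_{i+1}+2$. The result follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{lcs}]
Let $w$ be a reduced word of length $L$, with $L$ larger than a suitable absolute constant. Put $Q=\lceil\log L\rceil$, let $M$ be as in Proposition \ref{descent}, and set
\[
T=MQ^{2},\qquad h=\Big\lfloor\frac{\log L}{\log T}\Big\rfloor.
\]
Then $h$ is comparable to $\log L/(\log\log L)^{2}$. The sets $R_{1}\supset R_{T}\supset\cdots\supset R_{T^{h}}$ are nested. So there is $\ell=T^{j}$, with $0\leqslant j<h$, such that
\[
|R_{\ell}\setminus R_{\ell T}|\leqslant L/h.
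\]
Note that $\ell T\leqslant L$.

Cover $[1,L]$ by the maximal runs of length at least $\ell T$ and by the \textit{gaps}, that is, the maximal intervals in the complement of $R_{\ell T}$. Pass to a minimal subcover. Each position is then covered at most twice. The retained runs thus have total length at most $2L$, and there are at most $2L/(\ell T)$ of them. The total number of intervals is at most $5L/(\ell T)$.

By Proposition \ref{runcost}, the runs have total cost at most $2L/Q$. The gaps have total $\omega_{\ell}$-weight at most $L/Q+L/h$, and each of them obeys (\ref{gapcost}). Proposition \ref{glue} now gives, with absolute constants,
\begin{equation}
\dep_{\Q}(w)\leqslant C_{2}\Big(\frac{L}{Q}+\frac{L}{h}+\frac{L}{\ell T}\,\ell M\log L\Big)\leqslant C_{3}\,\frac{L(\log\log L)^{2}}{\log L}.\label{final}
\end{equation}
Shorter words are covered by Lemma \ref{trivial}, and the right side is increasing for $L\geqslant16$. After enlarging $C_{3}$, the final bound in (\ref{final}) therefore holds for all $L\geqslant16$ and all nonempty reduced words of length at most $L$.

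If $v$ and $v'$ are distinct reduced paths with at most $L$ steps, then $v^{-1}v'$ reduces to a nonempty word of length at most $2L$. Its depth is the first level at which $S(v)$ and $S(v')$ differ. This proves Theorem \ref{main}.

Finally, let $w\neq1$ lie in $D_{n}$ and have length $L$. Then $n\leqslant\dep_{\Q}(w)\leqslant L$, and (\ref{final}) gives
\[
L\geqslant\frac{n\log L}{C_{3}(\log\log L)^{2}}\geqslant\frac{cn\log n}{(\log\log n)^{2}}.
\]
This proves Theorem \ref{lcs}.
\end{proof}

\subsection{Inversion for random walks}

Let $B_{r}$ be the ball of radius $r$ about $1$ in the Cayley tree.

\begin{lem}\label{ball}
Every function on $B_{r}$ is the restriction of an element of $P_{2r}$. Equivalently, the elements of $B_{r}$ are linearly independent modulo $\aug^{2r+1}$.
\end{lem}

\begin{proof}
The case $r=0$ is clear. For $r\geqslant1$, by taking primitives it suffices to interpolate, for each $i$, an arbitrary function on the tails of the edges of $B_{r}$ with label $i$ by an element of $P_{2r-1}$. These tails lie in the subtree $B_{r-1}\cup B_{r-1}a_{i}^{-1}$. Taking primitives once more, it suffices to interpolate an arbitrary function on the edges of this subtree by an element of $E_{2r-2}$. Its edges with label $i$ have their heads in $B_{r-1}$, and its other edges have their tails in $B_{r-1}$. So the induction hypothesis applies to each label.
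\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
(1) Put $r=\lceil3\log_{2}n\rceil$ and $k=2r$, and condition on the length $m=|w|\leqslant n$. By symmetry, the reduced path of the simple random walk is then uniform among the reduced words of length $m$. In both models, given the first $t-r$ letters, the next $r$ letters are thus uniform on a set of at least $2^{r}$ words.

We first show that, with probability at least $1-1/n$, the vertices $g_{0},\cdots,g_{m}$ are linearly independent modulo $\aug^{k+1}$. Those with $t\leqslant r$ are independent by Lemma \ref{ball}. Let $t>r$, and condition on the first $t-r$ letters. By Lemma \ref{ball}, the elements $g_{t-r}v$ with $|v|=r$ are independent modulo the span of $g_{t-r}B_{r-1}$. Hence at most $n$ of them belong to
\[
\operatorname{span}(g_{0},\cdots,g_{t-r})+\operatorname{span}(g_{t-r}B_{r-1}).
\]
This space contains $g_{0},\cdots,g_{t-1}$. So $g_{t}$ depends linearly on its predecessors with probability at most $n2^{-r}\leqslant n^{-2}$. Summing over $t$ proves the claim.

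Assume that the vertices are independent. Then $E_{k}$ restricts onto the space of all functions on the edges of $w$. The rest of the argument is the rank argument of Prony's method, in the spirit of the flat extension theorem \cite{CF}. The signature up to level $3k+1$ determines the functional
\[
\tau(f)=\Sigma f(w)=\sum_{t=1}^{m}\sigma_{t}f(\varepsilon_{t}),\qquad f\in E_{3k}.
\]
The bilinear form $\tau(f_{1}f_{2})$ on $E_{k}$ has rank $m$.

Let $w'$ be a reduced word with $|w'|\leqslant m$ and with the same signature up to level $3k+1$. The bilinear form also factors through restriction to the edges of $w'$. Hence $|w'|=m$, this restriction is onto, and both restriction maps have the radical of the form as their kernel.

So $f|_{w}\mapsto f|_{w'}$, for $f\in E_{k}$, is a linear bijection between the two spaces of functions on edges. It preserves the nondegenerate form $\tau(f_{1}f_{2})$ and the trilinear form $\tau(f_{1}f_{2}f_{3})$, and is therefore multiplicative. An algebra isomorphism of $\Q^{m}$ is a permutation of the coordinates. Thus every edge of $w'$ agrees with some edge of $w$ on all of $E_{k}$, and the two have the same image in the Cayley graph of $\FF/D_{k+1}$.

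In that graph, $w$ traces a simple arc starting at $1$. The word $w'$ makes $m$ steps along this arc from its initial point, without backtracking. Hence $w'=w$.

(2) For a word of length at most $n$, a Magnus coefficient of degree $j$ is an integer of absolute value at most $\binom{n+j-1}{j}\leqslant n^{j}$. The signature up to level $k$ therefore takes at most $(2n^{k}+1)^{d^{k+1}}$ values. For $k\leqslant\theta\log_{d}n$ this number is $e^{o(n)}$. On the other hand, each value of $w$ has probability at most $\lambda^{n}$ for some $\lambda<1$. One can take $\lambda=1/d$ in the monotone case, and for the simple random walk Kesten's spectral radius $\lambda=\sqrt{2d-1}/d$ \cite{kesten}. The probability of success is thus at most $e^{o(n)}\lambda^{n}$.
\end{proof}

\begin{rem}
Theorem \ref{main} does not identify the true order of the worst case. By \cite{ET,elk}, at least $cL^{0.69}$ levels can be necessary, and we do not know whether $L^{1-\epsilon}$ levels always suffice for some $\epsilon>0$. In the proof above, the saving is limited by the term $L/h$ in (\ref{final}). It comes from runs which are too short to be treated separately and too long to be ignored modulo $2$.
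\end{rem}

\begin{thebibliography}{99}

\bibitem{BGLY}H. Boedihardjo, X. Geng, T. Lyons, D. Yang, The signature of a rough path: uniqueness, \textit{Adv. Math.} 293 (2016) 720--737.

\bibitem{CL}J. Chang, T. Lyons, Insertion algorithm for inverting the signature of a path, arXiv:1907.08423.

\bibitem{chen}K.T. Chen, Integration of paths: a faithful representation of paths by noncommutative formal power series, \textit{Trans. Amer. Math. Soc.} 89 (1958) 395--407.

\bibitem{CF}R. Curto, L. Fialkow, Solution of the truncated complex moment problem for flat data, \textit{Mem. Amer. Math. Soc.} 119 (568) (1996).

\bibitem{DS}M. Dud\'{\i}k, L. Schulman, Reconstruction from subsequences, \textit{J. Combin. Theory Ser. A} 103 (2003) 337--348.

\bibitem{elk}A. Elkasapy, A new construction for the shortest non-trivial element in the lower central series, arXiv:1610.09725.

\bibitem{ET}A. Elkasapy, A. Thom, On the length of the shortest non-trivial element in the derived and the lower central series, \textit{J. Group Theory} 18 (2015) 793--804.

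\bibitem{fox}R. Fox, Free differential calculus I, \textit{Ann. of Math.} 57 (1953) 547--560.

\bibitem{fried}J. Friedman, Sheaves on graphs, their homological invariants, and a proof of the Hanna Neumann conjecture, \textit{Mem. Amer. Math. Soc.} 233 (1100) (2015).

\bibitem{geng}X. Geng, Reconstruction for the signature of a rough path, \textit{Proc. Lond. Math. Soc.} 114 (2017) 495--526.

\bibitem{GQ}X. Geng, Z. Qian, On an inversion theorem for Stratonovich's signatures of multidimensional diffusion paths, arXiv:1304.6985.

\bibitem{HL}B. Hambly, T. Lyons, Uniqueness for the signature of a path of bounded variation and the reduced path group, \textit{Ann. of Math.} 171 (2010) 109--167.

\bibitem{kesten}H. Kesten, Symmetric random walks on groups, \textit{Trans. Amer. Math. Soc.} 92 (1959) 336--354.

\bibitem{KR}I. Krasikov, Y. Roditty, On a reconstruction problem for sequences, \textit{J. Combin. Theory Ser. A} 77 (1997) 344--348.

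\bibitem{kup}G. Kuperberg, Breaking the cubic barrier in the Solovay--Kitaev algorithm, arXiv:2306.13158.

\bibitem{LQ}Y. Le Jan, Z. Qian, Stratonovich's signatures of Brownian motion determine Brownian sample paths, \textit{Probab. Theory Relat. Fields} 157 (2013) 209--223.

\bibitem{LX}T. Lyons, W. Xu, Inverting the signature of a path, \textit{J. Eur. Math. Soc.} 20 (2018) 1655--1687.

\bibitem{MKS}W. Magnus, A. Karrass, D. Solitar, \textit{Combinatorial Group Theory}, Interscience, 1966.

\bibitem{MP}J. Malestein, A. Putman, On the self-intersections of curves deep in the lower central series of a surface group, \textit{Geom. Dedicata} 149 (2010) 73--84.

\bibitem{VV}L. Valiant, V. Vazirani, NP is as easy as detecting unique solutions, \textit{Theoret. Comput. Sci.} 47 (1986) 85--93.

\end{thebibliography}
\end{document}
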